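\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\def\dem{\paragraph{Proof :}}
\def\enddem{\hfill$\square$\vskip 3mm}
\def\Z{{\bf Z}} \def\Q{{\bf Q}} \def\R{{\bf R}} \def\C{{\bf C}}
\def\P{{\bf P}} \def\A{{\bf A}}
\def\br{{\rm Br}\,} \def\CH{{\rm CH}}

\title{Real approximation for zero-cycles on rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $X$ be a smooth projective variety over a number field $k$, and let $v$ be a real place. A zero-cycle on $X$ has an even or an odd number of points on each connected component of $X(k_v)$. One of the simplest local-global questions about zero-cycles is to decide which parities occur.

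For curves the answer comes from arithmetic duality. The Poitou--Tate sequence of the Jacobian, which Harari and Szamuely \cite{HS} extended to all 1-motives, describes the closure of the global divisor classes among the local ones. It follows that the Brauer group imposes the only conditions (\cite{Sa}, \cite{CT99}). This rests on the finiteness of the Tate--Shafarevich group.

Colliot-Th\'el\`ene, Sansuc, Kato and Saito conjectured the same answer in every dimension (\cite{CTS}, \cite{KS}, \cite{CT99}). Their conjecture, usually called (E), asserts the exactness of
$$
\CH_0(X)_{\wedge}\to\Big(\prod_v \CH_0'(X_v)\Big)_{\wedge}\to{\rm Hom}(\br X,\Q/\Z).
$$
Here $B_{\wedge}=\varprojlim B/n$. The group $\CH_0'(X_v)$ is $\CH_0(X_v)$ for finite $v$, and its quotient by the norms from $\C$ for infinite $v$.

Among rationally connected varieties, (E) is known for conic bundles over the line \cite{Sal}, for many other fibrations \cite{HW} and for homogeneous spaces of linear groups \cite{HW2}. The circle method applies to smooth hypersurfaces whose dimension is exponentially large in the degree \cite{Sk}. Tian and Xu \cite{TX} have recently proved a cohomological form of the conjecture over global function fields, for separably rationally connected varieties with a smooth model. Over number fields we know of no earlier unconditional approximation theorem at the real places that applies to an arbitrary Fano hypersurface. The natural approach is to move the cycles onto a curve, and it runs into the Tate--Shafarevich group of that curve.

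Our main result holds for all rationally connected varieties and assumes nothing about Tate--Shafarevich groups. We write $A_0$ for the group of classes of degree zero.

\begin{theo}\label{main}
Let $X$ be a smooth projective rationally connected variety over a number field $k$, and let $v_0$ be a real place. Let $z\in A_0(X_{v_0})$ be orthogonal to $\br X_{v_0}$. Then there exists $a\in A_0(X)$ whose image in $A_0(X_{v_0})$ is $z$ and whose image in $A_0(X_v)$ is zero for every other place $v$.
\end{theo}

When the Brauer group sees nothing, this answers the opening question completely.

\begin{cor}\label{fano}
Let $X$ be a smooth Fano complete intersection of dimension at least $3$ over $k$, for instance a smooth hypersurface of degree $d\le n$ in $\P^n$ with $n\geq 4$. Then the map
$$A_0(X)\to\bigoplus_{v\ {\rm real}}A_0(X_v)$$
is surjective. In other words, every family of parities on the real components whose sum is even at each real place comes from a zero-cycle of degree zero on $X$.
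\end{cor}

Such varieties can have many real components. A small deformation of a union of $d/2$ disjoint spheres is an example. The corollary has a concrete consequence for algebraic points.

\begin{cor}\label{points}
Let $X$ be as in Corollary \ref{fano} with $k=\Q$, and assume that $X$ has a zero-cycle of odd degree. Then the algebraic points of $X(\R)$ all of whose other conjugates are non-real are dense in $X(\R)$.
\end{cor}

These results fall short of (E) for rationally connected varieties. They do not produce zero-cycles of degree one. They also do not approximate nonzero classes at finite places, or real classes that pair nontrivially with $\br X_{v_0}$.

Let us explain how the Tate--Shafarevich group is avoided. For a conic bundle over a curve, the zero-cycles that become trivial on the base are governed by class field theory alone. This observation comes from the work of Salberger \cite{Sal} and Colliot-Th\'el\`ene \cite{CT00}. We therefore look for a family of conics in $X$ in which the difference of two real points $x$, $x'$ becomes such a cycle. In Section 2 we construct a real arc of conics without real points. At its two ends the conic breaks into conjugate halves, which meet at $x$ and at $x'$ respectively. If $x$ and $x'$ are Brauer equivalent, both ends can be put on the same irreducible boundary divisor. In Section 3 Hilbert's irreducibility theorem turns them into two real places of a single closed point. Their contributions to the reciprocity law then cancel.

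The arc is obtained by making a continuous homotopy holomorphic through the insertion of many rational curves. This principle goes back to Donaldson \cite{Do} and Gournay \cite{Go}. For rationally connected varieties it has recently been developed by Du, Guo and Xie \cite{DGX} and by Hu and Wu \cite{HuWu}; see \cite{BW} and \cite{Wu} for approximation over real curves. We need an equivariant version with a parameter and with control of the ends, and we prove it directly. The use of combs is due to Koll\'ar, Miyaoka and Mori (see \cite{Ko}).

\bigskip
{\bf\large Some notation and conventions}
\smallskip

A {\em rationally connected} variety is smooth, projective, geometrically integral and geometrically rationally connected. We write $X_v=X\times_k k_v$. Complex conjugation is denoted by $\sigma$, and $G=\{1,\sigma\}$. Two real points of a variety $X$ over $\R$ are {\em Brauer equivalent} if each element of $\br X$ takes the same value at them.

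\section{Preliminaries on zero-cycles}

Let $Y$ be a smooth projective geometrically integral variety over $\R$. By \cite{CTI}, taking parities identifies $A_0(Y)/2$ with the group of elements of sum zero in $(\Z/2)^{\pi_0(Y(\R))}$. If $Y$ is rationally connected, then $A_0(Y_\C)=0$, hence $2A_0(Y)=0$. A class of degree zero on $Y$ is then determined by its parities.

Our only deep arithmetic input is the following case of \cite{HW}, Theorem 1.4.

\begin{theo}[Harpaz--Wittenberg]\label{hw}
Let $Z$ be a smooth projective geometrically integral variety over a number field, with a dominant morphism $Z\to\P^1$. Assume that the generic fibre is birational to a homogeneous space of a connected linear group with connected geometric stabilisers. Then $Z$ satisfies {\rm (E)}.
\end{theo}

\begin{lem}\label{exact}
Let $Z$ be a rationally connected variety over $k$ satisfying {\rm (E)}. Let $v_0$ be a real place and let $w\in A_0(Z_{v_0})$ be orthogonal to $\br Z$. Then some element of $A_0(Z)$ localises to $w$ at $v_0$ and to $0$ at all other places.
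\end{lem}

\dem There is an even integer $e>0$ that kills $A_0(Z_K)$ for all fields $K\supset k$ (\cite{CT05}, Proposition 11). By (E), the family equal to $w$ at $v_0$ and to $0$ elsewhere comes from an element of $\CH_0(Z)_\wedge\simeq\widehat\Z\oplus A_0(Z)$. Its degree is zero, as one sees at a finite place, so it lies in $A_0(Z)$. At a finite place its image lies in $e\CH_0(Z_v)\cap A_0(Z_v)=0$. At a real place it has the required parities. At a complex place there is nothing to prove.\enddem

Next we translate Brauer equivalence into topology. We let $G$ act on the sphere $S^2$ by the antipodal map.

\begin{lem}\label{homotopy}
Let $X$ be rationally connected over $\R$, and let $x,x'\in X(\R)$ be Brauer equivalent. Then the constant maps $S^2\to X(\C)$ with values $x$ and $x'$ are $G$-equivariantly homotopic.
\end{lem}

\dem The space $X(\C)$ is simply connected, so $\pi:=\pi_2(X(\C))=H_2(X(\C),\Z)$. Equivariant maps $S^2\to X(\C)$ are sections of a bundle over $S^2/G$ with fibre $X(\C)$. The only obstruction to a homotopy between two sections is their difference class $\delta\in H^2(S^2/G,\pi)$. By Poincar\'e duality this group is the group of coinvariants of $\pi\otimes\Z(1)$. It is therefore enough to show that each
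$$\alpha\in{\rm Hom}_G(\pi,\Q/\Z(1))=H^2(X(\C),\Q/\Z(1))^G$$
maps $\delta$ to zero in $H^2(S^2/G,\Q/\Z(1))=\Q/\Z$.

Since $H^1(X(\C),\Q/\Z)=0$ and $X(\R)\neq\emptyset$, the Hochschild--Serre spectral sequence gives a split exact sequence
\begin{equation}\label{hs}
0\to\br\R\to H^2_G(X(\C),\Q/\Z(1))\to H^2(X(\C),\Q/\Z(1))^G\to 0 .
\end{equation}
The middle term is $H^2_{\text{\'et}}(X,\Q/\Z(1))$, and it maps onto $\br X$. Lift $\alpha$ to a class $\tilde\alpha$ in this group. Then $\alpha(\delta)$ is the difference of the pullbacks of $\tilde\alpha$ by the two constant maps. These pullbacks come from $\tilde\alpha(x)$ and $\tilde\alpha(x')$ in $\br\R$, which are equal.\enddem

\begin{lem}\label{reduction}
It suffices to prove Theorem \ref{main} when $X=X_1\times\P^3$ with $X_1$ rationally connected of positive dimension, and $z=[x]-[x']$ for two Brauer equivalent real points.
\end{lem}

\dem We may assume $z\neq 0$. Write $z=\sum_{i=1}^r([x_i]-[x'_i])$ with real points $x_i$, $x_i'$, which we may move into general position. Let $X_1$ be a smooth projective model of the symmetric power ${\rm Sym}^rX$. It is rationally connected. The cycles $\sum x_i$ and $\sum x'_i$ define real points $y$, $y'$ of $X_1$. The tautological correspondence from $X_1$ to $X$ is defined over $k$ and sends $[y]-[y']$ to $z$.

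Let $\alpha\in\br X_{1,v_0}$. Its pullback to the function field of $X^r_{v_0}$ is unramified, so it defines a symmetric class in $\br X^r_{v_0}$. By (\ref{hs}) and the K\"unneth formula, this class is the sum of a constant and of $\sum_i p_i^*\beta$ for some $\beta\in\br X_{v_0}$. Hence $\alpha(y)-\alpha(y')=\beta(z)=0$. Thus we may replace $X$ by $X_1$. Multiplying by $\P^3$ changes neither $\CH_0$ nor the Brauer group.\enddem

\section{Local results}

In this section $X=X_1\times\P^3$ is a variety over $\R$ of dimension $n$, with $X_1$ rationally connected of positive dimension.

Consider the family of conics ${\cal Q}\to\A^1$ given by
$$u^2+v^2=t\,w^2 .$$
In the coordinates $\xi=(u+iv)/w$ and $\eta=(u-iv)/w$ it becomes $\xi\eta=t$, and $\sigma(\xi,\eta)=(\bar\eta,\bar\xi)$. The fibre ${\cal Q}_0$ consists of two conjugate lines. The fibre $Q={\cal Q}_{-1}$ is the Riemann sphere with coordinate $\xi$ and the antipodal involution $\xi\mapsto-1/\bar\xi$.

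Let $P$ be $\P^1_\C$ or a geometric fibre of $\cal Q$. A {\em comb} over $P$ is a curve $C\subset P\times X$ which is the union of the graph $\Gamma$ of a morphism $f:P\to X$ and of finitely many {\em teeth} $\{p_i\}\times T_i$. Here the $p_i$ are distinct smooth points of $P$, and $T_i\subset X$ is a smooth free rational curve through $f(p_i)$. There may be no teeth at all.

Let $\cal N$ be the normal bundle of $C$. By \cite{GHS}, Lemma 2.6, its restriction to a tooth contains the normal bundle of that tooth as a subsheaf of full rank, so it is globally generated. By the same lemma, ${\cal N}|_\Gamma$ is the sheaf of sections of $f^*T_X$ with at most a simple pole at each $p_i$, in the direction of $T_i$. In particular
\begin{equation}\label{normal}
H^1(C,{\cal N})=H^1(\Gamma,{\cal N}|_\Gamma).
\end{equation}
We call $C$ {\em unobstructed} if this group vanishes. This is the case if $f$ is constant, and it remains true after adding teeth.

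Unobstructed combs form an open subscheme $M$ of the relative Hilbert scheme of ${\cal Q}\times X$ over $\A^1$, and the morphism $t:M\to\A^1$ is smooth (\cite{Ko}, I.2). We write $M_t$ for its fibres. If $X$ is defined over a subfield of $\R$, then so is $M$.

\begin{theo}\label{local}
Let $x,x'\in X(\R)$ be Brauer equivalent. After moving $x$ and $x'$ within their components, there is a path $c:[0,1]\to M(\R)$ such that:
\begin{enumerate}
\item $t(c(s))<0$ for $0<s<1$;
\item $c(0)$ and $c(1)$ are combs over ${\cal Q}_0$ whose graphs are constant, with values $x$ and $x'$;
\item $c(0)$ and $c(1)$ lie on the same connected component of $M_0(\C)$.
\end{enumerate}
\end{theo}

The proof occupies the rest of the section. We begin by fixing a supply of teeth.

\begin{lem}\label{teeth}
There is a smooth irreducible complex variety $W$ of very free embeddings $\P^1_\C\to X_\C$ such that evaluation at $\infty$ is a smooth surjection $W\to X_\C$ with geometrically irreducible generic fibre. Moreover, for each $y\in X(\C)$ the tangent directions at $\infty$ of the members above $y$ span $T_yX$.
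\end{lem}

\dem By \cite{TX}, Proposition 3.2, there is an irreducible family of very free maps $\P^1\to X_{1,\C}$ whose evaluation at $\infty$ is smooth and surjective with geometrically integral generic fibre. Take its product with the family of parametrised lines in $\P^3$. The result is a family of very free embeddings into $X_\C$ with the same properties.

Let $W$ be the component containing this family in the smooth scheme of all very free embeddings. The generic fibre of $W\to X_\C$ is smooth and irreducible, and it receives a map from a geometrically irreducible variety. So it is geometrically irreducible. For $g\in W$ we have $H^1(\P^1,g^*T_X(-2))=0$, so taking the $1$-jet at $\infty$ is a smooth morphism. This gives the last assertion.\enddem

Fix a dense Zariski open subset $X^\circ\subset X(\C)$ over which the fibres of $W$ are irreducible. Call a connected component $\Omega$ of $M_{-1}(\R)$ {\em good} if it contains a comb whose map $f$ takes some value in $X^\circ$. By {\em adding a pair of teeth} to a real comb we mean adding a member of $W$ above a point $\xi$ that carries no tooth, together with its conjugate above $\sigma\xi$.

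\begin{lem}\label{plus}
Let $\Omega$ be a good component. All combs obtained by adding a pair of teeth to a member of $\Omega$ lie in a single component $\Omega^+$, which is again good.
\end{lem}

\dem The pairs $(C,\xi)\in\Omega\times Q(\C)$ such that $C$ has no tooth above $\xi$ form a connected real analytic manifold. The map $(C,\xi)\mapsto f(\xi)$ is real analytic. The inverse image of $X^\circ$ is nonempty, hence dense. So the pullback of $W(\C)$ is a surjective submersion onto a connected manifold, with connected fibres over a dense subset. Its total space is therefore connected, and it maps continuously to $M_{-1}(\R)$.\enddem

We say that two good components are {\em stably equal} if they become equal after applying $\Omega\mapsto\Omega^+$ some number of times to each. This is an equivalence relation. Our aim is to show that the components of the constant maps $x$ and $x'$ are stably equal.

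\medskip

Let $H$ be the space of combs over $\P^1_\C$, with coordinate $\tau$, whose teeth lie over $1/2<|\tau|<2$ and which satisfy $H^1(C,{\cal N}(-0-\infty))=0$. It is a complex manifold. For $\lambda\in H$ we write $\lambda\langle\tau\rangle\in X(\C)$ for the value of its graph at $\tau$. This is holomorphic in $(\lambda,\tau)$ for $|\tau|<1/2$ and for $|\tau|>2$. The map
$$e=(e_0,e_\infty):H\to X(\C)\times X(\C),\qquad\lambda\mapsto(\lambda\langle0\rangle,\lambda\langle\infty\rangle)$$
is a submersion.

Let $B$ be the manifold of $n$-tuples of members of $W$ through a common point $y$ whose tangent directions at $y$ are independent. By Lemma \ref{teeth}, the map $B\to X(\C)$ is a surjective submersion with connected fibres over $X^\circ$. Fix $n$ distinct points on the circle $|\tau|=1$, and attach the $n$ curves at these points to the constant graph $y$. The resulting comb has ${\cal N}|_\Gamma\simeq{\cal O}(1)^n$. We thus get a holomorphic map $B\to H$ lying over the diagonal.

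Let $S^1\subset Q(\C)$ be the circle $|\xi|=1$. By a {\em loop} we mean a real analytic map from $S^1$ to a complex manifold. It extends holomorphically to an annulus. A {\em chain with $m$ slots} consists of loops $f_0,\dots,f_m$ in $X(\C)$, with $f_0$ equivariant and $f_m$ constant, together with one of the following for each $j=1,\dots,m$:
\begin{itemize}
\item a loop $\lambda_j$ in $H$ with $e\circ\lambda_j=(f_{j-1},f_j)$, in which case slot $j$ is {\em occupied};
\item the condition $f_{j-1}=f_j$, in which case slot $j$ is {\em empty}.
\end{itemize}

We now glue a chain into a real comb. Choose $\rho>1$ such that all its loops are holomorphic on $1/\rho\le|\xi|\le\rho$, and choose radii
$$1<\rho_0<\rho_0'<r_1<\rho_1<\rho_1'<\dots<r_m<\rho_m<\rho'_m<\rho .$$
Define closed subsets of $Q(\C)$ by
$$A_0=\{1/\rho_0'\le|\xi|\le\rho_0'\},\qquad A_j=\{\rho_{j-1}\le|\xi|\le\rho'_j\},\qquad A_{m+1}=\{|\xi|\ge\rho_m\},$$
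where $1\le j\le m$. Put $O_j=A_j\cap A_{j+1}$. The $A_j$ and their conjugates cover $Q(\C)$.

Let $\cal B$ be the space of tuples $(\mu_0,\dots,\mu_{m+1})$, where $\mu_j$ is continuous on $A_j$ and holomorphic in its interior, and $\mu_0$ is equivariant. The target of $\mu_j$ is $H$ if $j$ is an occupied slot, and $X(\C)$ otherwise. We give $\cal B$ the topology of uniform convergence. The chain defines a point of $\cal B$: take $\mu_j=\lambda_j$ for occupied slots, $\mu_j=f_j$ for the other $j\le m$, and $\mu_{m+1}=f_m$.

For an integer $N$ put $\tau_j(\xi)=(\xi/r_j)^N$. Set $F_j(\xi)=\mu_j(\xi)\langle\tau_j(\xi)\rangle$ if slot $j$ is occupied, and $F_j=\mu_j$ otherwise. Let $\Sigma_N\subset\cal B$ be the set of solutions of
\begin{equation}\label{glue}
F_j=F_{j+1}\quad\text{on }O_j\qquad(0\le j\le m).
\end{equation}
A solution defines a real curve in $Q\times X$ as follows. Above an occupied $A_j$, take the set of $(\xi,y)$ such that $(\tau_j(\xi),y)$ lies on the comb $\mu_j(\xi)$. Above the other $A_j$, take the graph of $\mu_j$. Then add the conjugates.

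\begin{prop}\label{gluing}
Each chain has arbitrarily small open neighbourhoods ${\cal V}\subset\cal B$ with the following property. For all large $N$ the set $\Sigma_N\cap\cal V$ is nonempty and connected, and the construction above maps it continuously to $M_{-1}(\R)$.
\end{prop}

\dem We use the charts given by part 1 of the lemma in the appendix. They identify a neighbourhood of the chain with a ball in a real Banach space. They also turn (\ref{glue}) into an equation $\Psi_N=0$, where $\Psi_N$ takes values in the sum of the Banach spaces of sections of $f_j^*T_X$ over $O_j$.

As $N\to\infty$, the function $\tau_j$ tends uniformly to $0$ on $O_{j-1}$ and to $\infty$ on $O_j$. Hence $\Psi_N$ converges in the $C^1$ topology, near the chain, to a map $\Psi_\infty$. This map is obtained by replacing $F_j$, for each occupied slot, by $e_0\circ\mu_j$ on $O_{j-1}$ and by $e_\infty\circ\mu_j$ on $O_j$. The chain is a zero of $\Psi_\infty$.

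We claim that $d\Psi_\infty$ has a bounded right inverse there. For an occupied slot the surjection
$$\lambda_j^*T_H\to f_{j-1}^*T_X\oplus f_j^*T_X$$
splits holomorphically over the annulus. So the variations of $e_0\circ\mu_j$ and $e_\infty\circ\mu_j$ can be prescribed independently. The linear problem therefore breaks up, at the occupied slots and their conjugates, into separate additive Cousin problems. Each is posed on an annulus, on a disc, or (if all slots are empty) on the sphere. The bundle is $f_j^*T_X$ for some $j$, and it is trivial: on an annulus all holomorphic bundles are, and in the other two cases $f_j$ is constant. Laurent decomposition solves these problems by bounded operators. For the problem containing $A_0$ we average the solution with its conjugate. This proves the claim.

By the implicit function theorem there are local coordinates in which $\Psi_\infty$ is the second projection of a product of two small balls. Let $\cal V$ be such a product. For large $N$ the set $\Sigma_N\cap\cal V$ is a graph over the first ball, and $d\Psi_N$ is surjective along it. In particular this set is nonempty and connected.

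Next we check that the glued curves are combs. Near a tooth, the universal curve over $H\times\P^1$ has an equation of the form
$$(\tau-a(\lambda))\,\beta_0=\varepsilon(\lambda)\,\beta_1,\qquad(\beta_0:\beta_1)\in\P^1,$$
with $a$ and $\varepsilon$ holomorphic. We pull it back by $\xi\mapsto(\mu_j(\xi),\tau_j(\xi))$. Where $1/2\le|\tau_j|\le2$ we have $|\tau_j'|\ge N/2\rho$, while $\mu_j'$ is bounded uniformly on $\cal V$. So for large $N$ the function $\tau_j-a\circ\mu_j$ has only simple zeros. The pullback is then a graph with reduced teeth, and it varies in a flat family with $\mu_j$. We obtain a continuous map from $\Sigma_N\cap\cal V$ to the real points of the Hilbert scheme, and its values are combs.

It remains to see that these combs are unobstructed. A tangent vector to $\cal B$ at a solution deforms the part of the curve above each $A_j$. It therefore gives sections of ${\cal N}|_\Gamma$ over the $A_j$, and $d\Psi_N$ computes their differences on the $O_j$. The group $H^1(\Gamma,{\cal N}|_\Gamma)$ is spanned by the classes $\omega+\sigma\omega$, where $\omega$ is represented by a section holomorphic near $O_0$. These classes vanish because $d\Psi_N$ is surjective. We conclude by (\ref{normal}).\enddem

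The next lemma lets us fill a slot between two nearby loops.

\begin{lem}\label{connector}
Let $\gamma$ be a loop in $X(\C)$ that meets $X^\circ$. There is a holomorphic map $\Lambda(\xi,y,y')\in H$, defined for $\xi$ near $S^1$ and $y,y'$ near $\gamma(\xi)$, such that $e(\Lambda(\xi,y,y'))=(y,y')$ and such that $(\xi,y)\mapsto\Lambda(\xi,y,y)$ factors through $B$.
\end{lem}

\dem We first lift $\gamma$ to $B$. As $\gamma$ is real analytic, only finitely many of its points lie outside $X^\circ$. Divide $S^1$ into arcs over which $\gamma$ lifts and whose endpoints map to $X^\circ$. At an endpoint the two lifts can be joined by a path in the fibre. Since $B\to X(\C)$ is a submersion, this path can be spread over a short adjacent arc. This gives a continuous section of the real analytic submersion $\gamma^*B\to S^1$, which we approximate by a real analytic section.

Now apply part 2 of the lemma in the appendix twice. Applied to $B\to X(\C)$, it gives a map $b(\xi,y)\in B$ above $y$, defined on a Stein neighbourhood of the graph of $\gamma$. Applied to $e$ and to the image of $b$ in $H$, it gives $\Lambda$.\enddem

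\noindent{\bf Proof of Theorem \ref{local}:} The components of $X(\R)$ are Zariski dense, so we may assume $x,x'\in X^\circ$. Lemma \ref{homotopy} gives equivariant maps $h_s:Q(\C)\to X(\C)$, $0\le s\le1$, with $h_0=x$ and $h_1=x'$. The complement of $X^\circ$ has real codimension at least $2$, and $G$ acts freely on $Q(\C)$. We may therefore assume that $h_s(1)\in X^\circ$ for all $s$.

Identify the hemisphere $|\xi|\ge1$ with the closed unit disc by a homeomorphism that is the identity on $S^1$, and put
$$\gamma_{s,\theta}(\xi)=h_s\big((1-\theta)\xi+\theta\big)\qquad(\xi\in S^1,\ 0\le\theta\le1).$$
Then $\gamma_{s,0}$ is equivariant and $\gamma_{s,1}$ is constant. Moreover $\gamma_{0,\theta}=x$, $\gamma_{1,\theta}=x'$, and $\gamma_{s,\theta}(1)\in X^\circ$.

To make these maps real analytic, embed $X(\C)$ real analytically in a Euclidean space on which $\sigma$ acts by a linear isometry. Convolve the $\gamma_{s,\theta}$ with a Poisson kernel close to the Dirac mass, and project back to the nearest point of $X(\C)$. All the properties just listed are preserved. The new $\gamma_{s,\theta}$ are holomorphic on a fixed annulus and depend continuously on $(s,\theta)$ there.

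By Lemma \ref{connector} and compactness, we can divide the square into rectangles $R_{ij}=[s_{i-1},s_i]\times[\theta_{j-1},\theta_j]$ and choose maps $\Lambda_{ij}$ such that the loop
$$\Lambda_{ij}[p,q]:\ \xi\mapsto\Lambda_{ij}(\xi,\gamma_p(\xi),\gamma_q(\xi))$$
is defined for all $p,q\in R_{ij}$. We call the loops $\Lambda_{ij}[p,p]$ {\em trivial}. We shall use chains with one slot for each pair $(i,j)$, the slots being ordered first by $j$ and then by $i$.

For $s\in[s_{i-1},s_i]$, let ${\bf c}_i(s)$ be the chain in which slot $(i,j)$ contains $\Lambda_{ij}[(s,\theta_{j-1}),(s,\theta_j)]$ for each $j$, and all other slots are empty. We can pass from ${\bf c}_i(s_i)$ to ${\bf c}_{i+1}(s_i)$ one value of $j$ at a time. To do so, put into the slots $(i,j)$ and $(i+1,j)$ the loops
$$\Lambda_{ij}[(s_i,\theta_{j-1}),(s_i,\theta)]\quad\text{and}\quad\Lambda_{i+1,j}[(s_i,\theta),(s_i,\theta_j)],$$
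and let $\theta$ decrease from $\theta_j$ to $\theta_{j-1}$. The second loop is trivial at the start, and the first is trivial at the end. At $s=0$ and at $s=1$ all occupied slots contain trivial loops. Thus the empty chain with value $x$ is joined to the empty chain with value $x'$ by finitely many steps of two kinds:
\begin{itemize}
\item[(a)] following a compact path of chains with a fixed set of occupied slots;
\item[(b)] inserting a trivial loop into an empty slot, or removing it.
\end{itemize}

Fix one system of radii for all these chains. For large $N$, Proposition \ref{gluing} attaches to each chain a component of $M_{-1}(\R)$. This component is good because $f_0(1)\in X^\circ$.

For a step of type (a), cover the path by finitely many neighbourhoods $\cal V$ as in the proposition, so that two consecutive ones contain a common chain. Applying the proposition to that chain shows that their intersection meets $\Sigma_N$ for large $N$. So the component is the same at both ends of the step.

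For a step of type (b), take a solution close to the chain in which the slot is empty. Its entry in that slot is a map $\mu$ to $X(\C)$. Replace this entry by $\xi\mapsto\Lambda_{ij}(\xi,\mu(\xi),\mu(\xi))$. Combs coming from $B$ have constant graph, so (\ref{glue}) still holds. We obtain a solution close to the other chain, and its comb is the old one with $nN$ pairs of teeth added.

Taking $N$ large enough for all the steps, we conclude that the components of the constant maps $x$ and $x'$ are stably equal. All members of $W$ have the same positive degree, so the same number $r$ of pairs of teeth must be added to each. Fix distinct $\xi_1,\dots,\xi_r\in\C$ with $|\xi_l|>1$. By Lemma \ref{plus} we may place the teeth from $W$ above the $\xi_l$ in both cases. The two resulting combs are joined by a path in $M_{-1}(\R)$.

Now let $t$ increase from $-1$ to $0$. Keep the constant graph, the teeth above $\xi=\xi_l$ and their conjugates above $\eta=\bar\xi_l$. This extends the path at both ends and gives properties 1 and 2.

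Finally, consider all combs over ${\cal Q}_0$ with constant graph, with teeth from $W$ above $\xi=\xi_l$ and teeth from $\sigma W$ above $\eta=\bar\xi_l$. They are parametrised by the fibre product over $X_\C$ of $r$ copies of $W$ and $r$ copies of $\sigma W$. This variety is smooth over $X_\C$ with irreducible generic fibre, so it is irreducible. Its image in $M_0(\C)$ contains $c(0)$ and $c(1)$, which proves property 3.\enddem

\section{Global results}

In this section $k$ is a number field with a real place $v_0$, and we view $k$ as a subfield of $\R$ by means of $v_0$. We first replace the path of Theorem \ref{local} by an algebraic curve.

\begin{lem}\label{curve}
Let $Y$ be a smooth quasi-projective geometrically integral $k$-variety of dimension $m\ge3$. Let $F$ be a finite set of closed points, and let finitely many disjoint smooth compact arcs in $Y(\R)$ be given.
\begin{enumerate}
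\item There is a smooth, locally closed, geometrically integral curve $D^\circ\subset Y$ containing $F$, such that $D^\circ(\R)$ contains arcs arbitrarily $C^1$-close to the given ones and passing through the same points of $F$.
\item Suppose that $F=\emptyset$ and that $\Delta\subset Y$ is a smooth geometrically integral divisor with a real point. Then we may also require that $D^\circ\cap\Delta$ be a single closed point.
\end{enumerate}
\end{lem}

\dem In a projective closure of $Y$, take a general positive combination of squares of forms of large degree that cut out the boundary. Removing its zero locus, we may assume that $Y$ is affine without losing $F$ or any real point.

Prolong the arcs slightly. Near them they are cut out transversally by $m-1$ smooth functions. These functions are combinations, with smooth coefficients, of generators of the ideal of $F$. By the Weierstrass theorem they can be approximated in the $C^1$ topology by polynomials in that ideal.

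For a large degree bound, let $P$ be the affine space of $(m-1)$-tuples of such polynomials. The tuples whose zero locus contains arcs as required fill a nonempty open subset of $P(\R)$. By Bertini's theorem \cite{AK}, a general tuple defines a smooth geometrically integral curve. This proves part 1.

In part 2, the incidence variety in $\Delta\times P$ is a vector bundle over $\Delta$, so it is geometrically integral. It is generically finite over $P$. We conclude by Hilbert's irreducibility theorem with approximation at $v_0$ \cite{Ek}.\enddem

The next proposition is the step where the Jacobian of the curve drops out.

\begin{prop}\label{conic}
Let $X$ be rationally connected over $k$. Let $D$ be a smooth projective geometrically integral $k$-curve and $t\in k(D)^\times$. Let $S\to D$ be a conic bundle with generic fibre $u^2+v^2=tw^2$, and let $\psi:S\dashrightarrow X$ be a rational map. Let $x,x'\in X(\R)$, and assume that there is a closed arc $J\subset D(\R)$ such that:
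\begin{enumerate}
\item $t$ has no poles on $J$ and exactly two zeros $d_1,d_2$, and these lie above the same closed point $d$ of $D$;
\item $t$ is positive at both ends of $J$;
\item $\psi$ maps the real points of the fibres near one end of $J$ into the component of $x$, and those near the other end into the component of $x'$.
\end{enumerate}
Then there exists $a\in A_0(X)$ localising to $[x]-[x']$ at $v_0$ and to $0$ at all other places.
\end{prop}

\dem Choose a smooth function on $D(\R)$ that is negative inside $J$, is positive outside $J$, and has simple zeros at the two ends. Approximate it in the $C^1$ topology by a function $\varphi\in k(D)$ without real poles. We may assume that $\varphi$ is finite and injective on the set of geometric zeros and poles of $t$. We view $\varphi$ as a finite morphism from $D$ to $\P^1$, whose coordinate we call $T$.

Let $Z\to\P^1$ be a smooth projective model of the Weil restriction, from $k(D)$ to $k(T)$, of the generic fibre of $S$. This Weil restriction is a projective homogeneous space, and geometrically it is a product of projective lines. So $Z$ is geometrically rational, and it satisfies (E) by Theorem \ref{hw}.

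A general point of $Z$ consists of a value of $T$ and a point $s_e\in S_e$ for each $e\in\varphi^{-1}(T)$. Sending it to $\sum_e\psi(s_e)$ defines a correspondence over $k$. It induces a map $\Phi:A_0(Z)\to A_0(X)$ that commutes with localisation.

Choose general real numbers $T_0$ close to $0$ and $T_1<\min\varphi(D(\R))$. The fibre of $\varphi$ above $T_0$ has exactly two real points. They are close to the ends of $J$, so $t$ is positive at both. The fibre above $T_1$ has no real point. We can therefore choose general points $P_0,P_1\in Z(\R)$ above $T_0$ and $T_1$. Put $w=[P_0]-[P_1]$. By assumption 3, the class $\Phi(w)$ has the same parities as $[x]-[x']$, so the two are equal. By Lemma \ref{exact}, it remains to show that $w$ is orthogonal to $\br Z$.

The geometric Picard group of the generic fibre of $Z\to\P^1$ is a permutation module, and its geometric Brauer group is zero. Hence each element of $\br Z$ comes from a class $\gamma\in\br k(T)$. We determine the residues of $\gamma$.

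Suppose first that a closed point $p\in\P^1$ is not the image of a zero or pole of $t$. Then the conic has good reduction above $p$, and its Weil restriction is smooth at $p$ with geometrically integral fibre. So the residue of $\gamma$ at $p$ is zero.

For an arbitrary $p$, note that over $k(\sqrt{-1})$ the generic fibre of $Z$ becomes a rational variety. So $\gamma$ becomes unramified over $k(\sqrt{-1})$. Its residue at $p$ is therefore either zero or the class of $-1$ in $k(p)^\times/k(p)^{\times2}$.

On the real line, the value of $\gamma$ in $\br\R$ jumps exactly at the real points where the residue is nonzero. By the choice of $\varphi$, the only such points that can lie between $T_1$ and $T_0$ are $\varphi(d_1)$ and $\varphi(d_2)$. They are two real places of the single closed point $\varphi(d)$. The residue at that point is zero or the class of $-1$, so the value jumps at both of them or at neither. Hence $\gamma(T_0)=\gamma(T_1)$, as required.\enddem

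\noindent{\bf Proof of Theorem \ref{main}:} By Lemma \ref{reduction} we may assume that $X=X_1\times\P^3$ and that $z=[x]-[x']$ with $x$, $x'$ Brauer equivalent. We may also assume that $x$ and $x'$ lie on different components. Let $c$ be a path as in Theorem \ref{local}. Let $\Delta$ be the geometric component of $M_0$ containing its ends, and let $Y$ be the geometric component of $M$ containing $\Delta$. Both are smooth and contain a real point, so both are defined over a finite extension $k'\subset\R$ of $k$.

It suffices to prove the theorem over $k'$, at the place given by this embedding. Indeed, the norm to $k$ of the resulting class has the required localisations. So we may assume $k'=k$.

The function $t$ is a submersion on $Y(\R)$. We may therefore replace $c$ by a smooth embedded arc that crosses $t=0$ transversally at $c(0)$ and $c(1)$, and continues a little beyond them into the region $t>0$. Apply Lemma \ref{curve} to this arc and to $\Delta$, and let $D$ be the smooth completion of the resulting curve. We obtain an arc $J\subset D(\R)$ satisfying assumptions 1 and 2 of Proposition \ref{conic}.

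The universal comb is the graph of a morphism to $X$ away from its teeth. It thus defines a rational map $\psi$ from the pullback $S$ of $\cal Q$ to $X$. There are no teeth above the node of ${\cal Q}_0$. So the universal map is continuous at the nodes of the conics above $c(0)$ and $c(1)$, where it takes the values $x$ and $x'$. For small $t>0$ the real locus of ${\cal Q}_t$ is a small circle around the node. Hence assumption 3 holds if the prolongations are short and $J$ is close enough to the chosen arc. The theorem now follows from Proposition \ref{conic}.\enddem

\noindent{\bf Proof of Corollary \ref{fano}:} Fano varieties are rationally connected (\cite{Ko}, V.2.13). The Brauer group of a smooth complete intersection of dimension at least $3$ in characteristic zero comes from the base field (\cite{PV}, Appendix A). So every element of $A_0(X_v)$ is orthogonal to $\br X_v$. Apply Theorem \ref{main} at each real place and add the results.\enddem

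\noindent{\bf Proof of Corollary \ref{points}:} Let $x\in X(\R)$. By Corollary \ref{fano} there is a zero-cycle $y$ on $X$ whose parity is odd on the component of $x$ and even on the others. We may assume that $x$ is not in its support. The real points of odd multiplicity in $y-x$ can then be joined in pairs by disjoint arcs. Apply Lemma \ref{curve} to these arcs and to the support of $y$, and let $D$ be the smooth completion of the resulting curve. There is a point $x_1\in D(\R)$ close to $x$ such that $y-x_1$ has even parity on every component of $D(\R)$.

Add to $y$ twice an effective divisor of large degree on $D$. By the theorem of \cite{CTI} recalled in Section 1, the class of $y-x_1$ is a norm from $D_\C$. So $y$ is linearly equivalent over $\R$ to $x_1+E+\sigma E$, with $E$ very ample. We may move $E$ so that this divisor is reduced and has $x_1$ as its only real point.

The universal divisor over the linear system $|y|$ is geometrically integral. By Hilbert's irreducibility theorem with approximation, some member of $|y|$ close to $x_1+E+\sigma E$ is defined over $\Q$ and is a single closed point. It has exactly one real conjugate, and that conjugate is close to $x$.\enddem

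\begin{rema}\rm
Theorem \ref{main} also gives information about an arbitrary smooth projective $k$-variety $V$. Let $k'\subset\R$ be a finite extension of $k$, and let $X\to V_{k'}$ be a morphism with $X$ rationally connected. For example, $X$ may be a fibre of a rationally connected fibration over any base. Let $z\in A_0(X_\R)$ be orthogonal to $\br X_\R$. Applying the theorem over $k'$ and pushing forward, we see that the image of $z$ in $A_0(V_{v_0})$ comes from a global class that is trivial at all other places.
\end{rema}

\bigskip
\noindent{\bf\large Appendix : Neighbourhoods of holomorphic graphs}
\bigskip

We record two standard facts of Stein theory that were used in Section 2.

\medskip
\noindent{\bf Lemma.} {\it Let $U$ be a Stein manifold and $s:U\to E$ a holomorphic map to a complex manifold.
\begin{enumerate}
\item The graph of $s$ has arbitrarily small Stein neighbourhoods in $U\times E$. A sufficiently small neighbourhood is biholomorphic over $U$ to a neighbourhood of the zero section of $s^*T_E$, by a map whose vertical differential along the graph is the identity. If $s$ commutes with antiholomorphic involutions of $U$ and $E$, this chart can be chosen equivariant.
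\item Let $p:E\to Y$ be a holomorphic submersion. There is a holomorphic map $\Lambda$ to $E$, defined near the graph of $p\circ s$ in $U\times Y$, such that $p(\Lambda(u,y))=y$ and $\Lambda(u,p(s(u)))=s(u)$.
\end{enumerate}}

\dem The first two assertions of part 1 are Siu's theorem and the fibrewise form of the Docquier--Grauert theorem; see \cite{Fo}, Chapter 3. In the equivariant case, average the chart with its conjugate. The vertical differential is still the identity, so the average is again a chart.

For part 2, the surjection $s^*T_E\to(p\circ s)^*T_Y$ splits because $U$ is Stein. Use the chart to restrict $p$ to the image of a splitting. This restriction is a fibrewise local biholomorphism along the zero section, and $\Lambda$ is its inverse.\enddem

\begin{thebibliography}{99}
\bibitem{AK} A. Altman, S. Kleiman, Bertini theorems for hypersurface sections containing a subscheme, {\em Comm. Algebra} {\bf 7} (1979).
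\bibitem{BW} O. Benoist, O. Wittenberg, The tight approximation property, {\em J. reine angew. Math.} {\bf 776} (2021).
\bibitem{CT99} J.-L. Colliot-Th\'el\`ene, Conjectures de type local-global sur l'image des groupes de Chow dans la cohomologie \'etale, {\em Proc. Sympos. Pure Math.} {\bf 67} (1999).
\bibitem{CT00} J.-L. Colliot-Th\'el\`ene, Principe local-global pour les z\'ero-cycles sur les surfaces r\'egl\'ees, {\em J. Amer. Math. Soc.} {\bf 13} (2000).
\bibitem{CT05} J.-L. Colliot-Th\'el\`ene, Un th\'eor\`eme de finitude pour le groupe de Chow des z\'ero-cycles d'un groupe alg\'ebrique lin\'eaire sur un corps $p$-adique, {\em Invent. Math.} {\bf 159} (2005).
\bibitem{CTI} J.-L. Colliot-Th\'el\`ene, F. Ischebeck, L'\'equivalence rationnelle sur les cycles de dimension z\'ero des vari\'et\'es alg\'ebriques r\'eelles, {\em C. R. Acad. Sci. Paris} {\bf 292} (1981).
\bibitem{CTS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, On the Chow groups of certain rational surfaces: a sequel to a paper of S. Bloch, {\em Duke Math. J.} {\bf 48} (1981).
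\bibitem{Do} S. K. Donaldson, The approximation of instantons, {\em Geom. Funct. Anal.} {\bf 3} (1993).
\bibitem{DGX} Y.-H. Du, B. Guo, S.-Y. Xie, Algebraic approximation and Oka maps for rationally connected fibrations, arXiv:2609.11883.
\bibitem{Ek} T. Ekedahl, An effective version of Hilbert's irreducibility theorem, {\em S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989}, Birkh\"auser, 1990.
\bibitem{Fo} F. Forstneri\v{c}, {\em Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.
\bibitem{Go} A. Gournay, A Runge approximation theorem for pseudo-holomorphic maps, {\em Geom. Funct. Anal.} {\bf 22} (2012).
\bibitem{GHS} T. Graber, J. Harris, J. Starr, Families of rationally connected varieties, {\em J. Amer. Math. Soc.} {\bf 16} (2003).
\bibitem{HS} D. Harari, T. Szamuely, Arithmetic duality theorems for 1-motives, {\em J. reine angew. Math.} {\bf 578} (2005).
\bibitem{HW} Y. Harpaz, O. Wittenberg, On the fibration method for zero-cycles and rational points, {\em Ann. of Math.} {\bf 183} (2016).
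\bibitem{HW2} Y. Harpaz, O. Wittenberg, Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse, {\em J. Amer. Math. Soc.} {\bf 33} (2020).
\bibitem{HuWu} W. Hu, P. Wu, The integral Lawson cycle map for one-cycles on rational connected varieties, arXiv:2612.14622.
\bibitem{KS} K. Kato, S. Saito, Global class field theory of arithmetic schemes, {\em Contemp. Math.} {\bf 55} (1986).
\bibitem{Ko} J. Koll\'ar, {\em Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{PV} B. Poonen, J. F. Voloch, Random Diophantine equations (with appendices by J.-L. Colliot-Th\'el\`ene and N. M. Katz), {\em Progr. Math.} {\bf 226}, Birkh\"auser, 2004.
\bibitem{Sa} S. Saito, Some observations on motivic cohomology of arithmetic schemes, {\em Invent. Math.} {\bf 98} (1989).
\bibitem{Sal} P. Salberger, Zero-cycles on rational surfaces over number fields, {\em Invent. Math.} {\bf 91} (1988).
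\bibitem{Sk} C. M. Skinner, Forms over number fields and weak approximation, {\em Compositio Math.} {\bf 106} (1997).
\bibitem{TX} Z. Tian, Z. Xu, Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties, arXiv:2612.03876.
\bibitem{Wu} P. Wu, Approximation of sections over real curves, arXiv:2611.41331.
\end{thebibliography}

\end{document}
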